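\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\cO{\mathcal O}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\cB{\mathcal B}
\def\cT{\mathcal T}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Asymptotic growth of the local cohomology of powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

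\section{Introduction}

This paper is about the lengths of the local cohomology modules of powers of ideals and modules. If $I$ is an ideal in a Noetherian local ring $(R,\m)$ of dimension $d$, then
$$
H^0_\m(R/I^k)=(I^k)^{\rm sat}/I^k.
$$
The length of this module need not be a polynomial in $k$ for large $k$. Its quotient by $k^d/d!$ nevertheless has a limit, the epsilon multiplicity of Ulrich and Validashti \cite{UV}. We show that the higher local cohomology modules behave in the same way in equal characteristic zero, and that they do not in positive characteristic.

Write $\lambda$ for length. Let $F$ be a free $R$-module of finite rank and let $E\subset F$ be a submodule of rank $e$; that is, $E$ becomes free of rank $e$ over the total ring of fractions of $R$. We denote by $F^k$ and $E^k$ the components of degree $k$ of $\Sym(F)$ and of its subalgebra $R[E]$ generated by $E$. Our starting point is the theorem of Cutkosky \cite[Theorem 1.1]{C1} that $\lambda(H^0_\m(F^k/E^k))/k^{d+e-1}$ converges when $R$ is a domain of depth $\ge2$, essentially of finite type over a field of characteristic zero or over a perfect field over which $R/\m$ is algebraic. Our main result is the following.

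\begin{Theorem}\label{Main}
Suppose that $(R,\m)$ is a Noetherian local ring of dimension $d$ which contains $\QQ$, and that $i\ge0$.
\begin{enumerate}
\item[1)] Let $M=\bigoplus M_k$ be a finitely generated graded module over a standard graded $R$-algebra, with $\dim M\le\delta+1$ and $\delta\ge1$. If $H^j_\m(M_k)$ has finite length for all $j\le i$ and $k\gg0$, then the limit
$$
\lim_{k\to\infty}\frac{\lambda(H^i_\m(M_k))}{k^{\delta}}\in\RR
$$
exists.
\item[2)] Let $I$ be an ideal of $R$. If $H^j_\m(R/I^k)$ has finite length for all $j\le i$ and $k\gg0$, then the limit
$$
\lim_{k\to\infty}\frac{\lambda(H^i_\m(R/I^k))}{k^{d}}\in\RR
$$
exists.
\end{enumerate}
\end{Theorem}

The proof is completed in Section \ref{Local}. The hypothesis of 2) holds, for instance, when $R$ is Cohen-Macaulay, $I$ is locally generated by a regular sequence of length $h$ on the punctured spectrum, and $i<d-h$.

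If $R$ has depth $\ge i+2$, then $H^j_\m(F^k/E^k)\cong H^{j+1}_\m(E^k)$ for $j\le i$. Taking $M=R[E]$, we get the next statement. Its case $i=0$, where the finiteness is automatic, contains Cutkosky's theorem in characteristic zero.

\begin{Corollary}\label{CorMod}
Suppose that $R$ contains $\QQ$ and has depth $\ge i+2$, and that $H^j_\m(F^k/E^k)$ has finite length for all $j\le i$ and $k\gg0$. Then the limit
$$
\lim_{k\to\infty}\frac{\lambda(H^i_\m(F^k/E^k))}{k^{d+e-1}}\in\RR
$$
exists.
\end{Corollary}

For $i=0$, the existence of the limit was first proven for homogeneous ideals in \cite{CHST}. After \cite{C1}, Cutkosky proved it for ideals and modules over analytically unramified local rings \cite{C2,C3}, and Das for reduced graded algebras over excellent rings \cite{D}. For ideals, Landsittel \cite{La} allowed $\hat R$ to have a nilradical of dimension $<d$, and Cutkosky \cite{C4} has recently removed all assumptions on $R$.

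Much less was known for $i>0$. Dao and Monta\~no \cite[Question 1.1]{DM} asked whether $\lambda(H^i_\m(R/I^k))/k^d$ is bounded when the lengths are finite, and when it has a limit. They obtained the limit for certain classes of monomial ideals, and a bound for homogeneous ideals of local complete intersections in projective space. Kenkel \cite{Ke} computed the limit for the maximal minors of a generic matrix with two rows over $\mathbb C$.

Fujita approximation and Okounkov bodies, which underlie the results for $i=0$, depend on multiplying sections, and we use neither in proving Theorem \ref{Main}. Instead we reduce modulo a prime $p$ which is large compared with $k$, and use the Frobenius map to bound the term of index $pk$ by the term of index $k$. The prime number theorem then forces convergence. This argument takes place on a projective variety, where it gives the following theorem.

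\begin{Theorem}\label{Global}
Suppose that $X$ is a projective variety of dimension $\delta$ over a field of characteristic zero, and that $\cL$ is a line bundle on $X$. Then the limit $\lim_{k\to\infty}h^i(X,\cL^k)/k^\delta$ exists for every $i$.
\end{Theorem}

Thus the asymptotic cohomological functions, defined by K\"uronya \cite{Ku} as limsups, are limits in characteristic zero. This is recorded as an open problem by Li \cite{Li}, who reduces it to the case of reduced schemes.

In Section \ref{Eps} we return to $i=0$, and deduce from \cite{C4} that no assumption on the characteristic or on nilpotent elements is needed for modules either.

\begin{Theorem}\label{EpsThm}
Suppose that $(R,\m)$ is a Noetherian local ring of dimension $d$ and of positive depth, and that $E\subset F$ has rank $e$. Then the limit
$$
\lim_{k\to\infty}\frac{\lambda(E^k:_{F^k}\m^\infty/E^k)}{k^{d+e-1}}\in\RR
$$
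exists. Thus the epsilon multiplicity of $E$ is a limit.
\end{Theorem}

In depth zero the quotient can be unbounded, as one sees by taking $E=0$ and $F$ of large rank.

It is natural to ask for Theorem \ref{Main} in all characteristics, or under the sole assumption that the $i$-th local cohomology has finite length. We show in Section \ref{Examples} that both statements are false.

\begin{Theorem}\label{Counter}
\begin{enumerate}
\item[1)] Over every field of positive characteristic there are counterexamples to Corollary \ref{CorMod} (with $i=1$ and $R$ regular of dimension $3$), to 2) of Theorem \ref{Main} (with $i=2$ and $R$ a quadric hypersurface), and to Theorem \ref{Global} (with $X$ a smooth threefold).
\item[2)] There is an ideal $I$ in a normal local domain $R$ of dimension $10$, essentially of finite type over $\mathbb C$, such that $H^8_\m(R/I^k)$ has finite length for all $k$, and $\lambda(H^8_\m(R/I^k))/k^{10}\to\infty$.
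\end{enumerate}
\end{Theorem}

Part 2) gives a negative answer to \cite[Question 1.1(2)]{DM}. We do not know if such an example exists with $R$ regular, or if the limits for $i>0$ exist for $R[E]$ and $R/I^k$ over domains of mixed characteristic.

\section{Preliminaries}\label{Prelim}

Throughout, $y=y_1,\ldots,y_r$ are variables of degree one, and graded modules over a polynomial ring in $y$ are finitely generated. The letter $C$ denotes a constant, which may change from line to line. For $x=x_1,\ldots,x_d$, we write $K^\bullet(x^t;N)$ for the cohomological Koszul complex of $N$ on $x_1^t,\ldots,x_d^t$, and $H^j(x^t;N)$ for its cohomology.

Suppose that $E\subset F$ has rank $e$. The total ring of fractions of $R$ has depth zero at each maximal ideal, so over this ring $E$ becomes a direct summand of $F$, and $R[E]$ becomes a polynomial ring in $e$ variables. Hence the minimal primes of $R[E]$ correspond to the minimal primes $\p$ of $R$, and have dimension $\dim R/\p+e$. In particular, $\dim R[E]=d+e$.

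Let $X$ be a projective scheme over a field $K$, and let $\sigma_1,\ldots,\sigma_s$ be sections of line bundles $\cN_1,\ldots,\cN_s$, where $s\ge0$. For $t\in\NN^s$, let $\cK(t)$ be the tensor product of the complexes
$$
\cO_X\stackrel{\sigma_l^{t_l}}{\longrightarrow}\cN_l^{t_l},
$$
placed in degrees $0$ and $1$. We abbreviate $\cK(k,\ldots,k)$ to $\cK(k)$, and write $h^j$ for the dimension of hypercohomology.

\begin{Proposition}\label{Bound}
Suppose that $\cL_1,\ldots,\cL_n$ are line bundles on $X$, and that $\cG$ is a coherent sheaf whose support has dimension $\le\delta$. Then there is a constant $C$ such that
$$
\sum_jh^j(\cK(t)\otimes\cG\otimes\cL_1^{v_1}\otimes\cdots\otimes\cL_n^{v_n})\le C(1+|t|+|v|)^\delta
$$
for all $t\in\NN^s$ and $v\in\ZZ^n$. If $K$ has characteristic zero and the data are spread out over a sufficiently large finitely generated $\ZZ$-subalgebra $\Lambda$ of $K$, then a single constant works on all closed fibers.
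\end{Proposition}

\begin{proof}
Enlarging the group generated by the $\cL_a$, we may assume that they are very ample and that this group contains the $\cN_l$. We use induction on $\delta$, and for fixed $\delta$ on $s$. If $\delta=0$, the sum is at most $2^sh^0(\cG)$. In general, $\cG$ has a finite filtration whose quotients are twists of structure sheaves of integral subschemes. So we may assume that $\cG=\cO_Z$, with $Z$ integral of dimension $\delta$.

Suppose that $s=0$. Changing $v_a$ by one changes each $h^j$ by at most the total cohomology of a twist of $\cO_D$, where $D\subset Z$ is a fixed divisor of $\cL_a$. We reach $v=0$ in $|v|$ steps.

Suppose that $s>0$. The complex is acyclic if $t_s=0$, so let $t_s>0$. If $\sigma_s$ vanishes on $Z$, the complex is the direct sum of two shifted and twisted complexes for $\sigma_1,\ldots,\sigma_{s-1}$. Otherwise $\sigma_s$ defines a divisor $D$ on $Z$. The last tensor factor is then quasi-isomorphic on $Z$ to $\cN_s^{t_s}\otimes\cO_{t_sD}[-1]$, which is filtered by $t_s$ twists of $\cO_D[-1]$. In each case the bound follows by induction.

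This argument uses finitely many sheaves, finitely many short exact sequences, and finitely many numbers $h^j(\cO_Z)$. After enlarging $\Lambda$, these sheaves and their cohomology modules are flat over $\Lambda$. The sequences and the numbers are then preserved on every fiber, which proves the last statement.
\end{proof}

For a graded module $N$ over $T[y]$, where $T=K[[x_1,\ldots,x_d]]$ has maximal ideal $\m$, let $\gr N=\bigoplus_{b,k}\m^bN_k/\m^{b+1}N_k$. This is a bigraded $K[x,y]$-module of the same dimension as $N$.

\begin{Proposition}\label{GrBound}
Suppose that $\dim N\le\delta+1$, with $\delta\ge0$. There are positive constants $a$, $C$ and $k_0$, depending only on $\gr N$, such that the following hold for all $t\ge1$.
\begin{enumerate}
\item[1)] For all $k$, the subcomplex of $K^\bullet(x^t;N_k)$ with terms $\m^{a+jt}K^j(x^t;N_k)$ is acyclic.
\item[2)] $\sum_j\lambda(H^j(x^t;N_k))\le C(t+k)^\delta$ for $k\ge k_0$.
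\end{enumerate}
\end{Proposition}

\begin{proof}
Filter $K^\bullet(x^t;N_k)$ by the subcomplexes with terms $\m^{w+jt}K^j$. The associated graded complex is $K^\bullet(x^t;\gr N_k)$, graded by the weight $w$. Choose $a$ larger than the $x$-degrees of all generators in a finite bigraded free resolution of $\gr N$. The cohomology of $K^\bullet(x^t;K[x])$ has weights $\le0$, so that of $K^\bullet(x^t;\gr N_k)$ has weights $<a$. Since $N_k$ is complete, 1) follows.

The quotient by the subcomplex of 1) is finitely filtered, so
$$
\lambda(H^j(x^t;N_k))\le\dim_KH^j(x^t;\gr N_k).
$$
Extend the sheaf of $\gr N$ on $\mathbb A^d\times\PP^{r-1}$ to a coherent sheaf $\cG$ on $\PP^d\times\PP^{r-1}$ with support of dimension $\le\delta$, and take $\sigma_l=x_l$. The common zeros of the $\sigma_l$ lie in $\mathbb A^d\times\PP^{r-1}$. By Serre's theorem, the right side above equals $h^j(\cK(t)\otimes\cG(0,k))$ for $k\ge k_0$. Now apply Proposition \ref{Bound}.
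\end{proof}

The next proposition holds in every characteristic. For $N_k=R/I^k$ and $i=0$, it is a consequence of Swanson's theorem \cite{Sw}. The induction in its proof is a graded form of the d\'evissage of Raynaud and Gruson \cite{RG}.

\begin{Proposition}\label{Linear}
Suppose that $(R,\m)$ is a Noetherian local ring, and that either $N_k=M_k$ for a graded $R[y]$-module $M$, or $N_k=R/I^k$ for an ideal $I$. If $H^j_\m(N_k)$ has finite length for $j\le i$ and $k\gg0$, then there exists $c$ such that $\m^{ck}H^j_\m(N_k)=0$ for $j\le i$ and $k\gg0$.
\end{Proposition}

\begin{proof}
We may assume that $R$ is a quotient of a complete regular local ring $(Q,\n)$ of dimension $s$. Set $h=s-i-1$. By local duality, $\pd_{Q_\p}(N_k)_\p\le h$ for all primes $\p\ne\n$ and $k\gg0$. Further, $H^j_\m(N_k)\cong\Tor^Q_{s-j}(N_k,H^s_\n(Q))$. It therefore suffices to find, for each $\p\ne\n$, an element $f\in Q\setminus\p$ such that
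\begin{equation}\label{kill}
f^k\Tor^Q_a(N_k,-)=0\quad\mbox{for $a>h$ and $k\gg0$.}
\end{equation}
Indeed, finitely many of these elements generate an ideal containing a power of $\n$.

We first show, for any integer $h$ and any graded $Q[y]$-module $M$ with $\pd(M_k)_\p\le h$ for $k\gg0$, that (\ref{kill}) holds with $N_k=M_k$. We may discard the components of low degree. If $h<0$, then $M_\p=0$, and an element outside $\p$ kills $M$. Otherwise, replacing $M$ with an $h$-th syzygy over $Q[y]$, we may assume that $h=0$ and that all $(M_k)_\p$ are free.

Let $\kappa$ be the residue field of $\p$, which is infinite since $\p\neq\n$. We use induction on $n=\dim M\otimes_Q\kappa$, allowing any number of variables. If $M\otimes_Q\kappa=0$, then $M_\p=0$ and we are done. Otherwise, choose linear forms $z_1,\ldots,z_n\in Q[y]$ such that $M\otimes_Q\kappa$ is finite over $\kappa[z]$. By Nakayama's lemma, there are $k_0\ge1$ and $f\notin\p$ with $fM_k\subset\sum z_lM_{k-1}$ for $k\ge k_0$. Let $M'$ be the $Q[z]$-submodule generated by the $M_k$ with $k<k_0$. Then $f^kM_k\subset M'_k$ for $k\ge k_0$, so it is enough to treat $M'$.

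Choose a map $\Phi\to M'$ from a graded free $Q[z]$-module which, after tensoring with $\kappa$, is injective with a torsion cokernel. In each degree it is a split injection at $\p$. Hence its kernel is killed by an element outside $\p$, and the induction hypothesis applies to its cokernel. As the $\Phi_k$ are free over $Q$, the long exact sequences of $\Tor$ give (\ref{kill}) for $M'$.

Now let $N_k=R/I^k$. If $I_\p=R_\p$, we may take for $f$ an element outside $\p$ whose image is in $I$. Suppose that $I_\p\ne R_\p$. Compute $\Tor^{Q_\p}_a(-,\kappa)$ with the Koszul complex on a regular system of parameters. By the Artin-Rees lemma, for $k\gg0$ a cycle with coefficients in $I^k_\p$ lies in $I$ times the module of cycles with coefficients in $R_\p$. So the maps $\Tor_a(I^k_\p,\kappa)\to\Tor_a(R_\p,\kappa)$ are zero, and therefore
\begin{equation}\label{pds}
\pd_{Q_\p}R_\p\le h\quad\mbox{and}\quad\pd_{Q_\p}I^k_\p\le h-1\quad\mbox{for }k\gg0.
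\end{equation}
Apply the graded case to $\bigoplus_{k\ge0}R$ with the bound $h$, and to $\bigoplus_{k\ge0}I^k$ with the bound $h-1$. The long exact sequence of $\Tor$ gives (\ref{kill}).
\end{proof}

The following formula is familiar from the theory of standard systems of parameters.

\begin{Proposition}\label{Split}
Suppose that $x_1,\ldots,x_d$ is a system of parameters of $R$, that $N$ is a finitely generated $R$-module, and that $\m^aH^j_\m(N)=0$ for $j\le i$, where $a\ge1$. Then for $t\ge(i+1)a$ and $j\le i$,
$$
\lambda(H^j(x^t;N))=\sum_{l\le j}\binom{d}{j-l}\lambda(H^l_\m(N)).
$$
In particular, $\lambda(H^i_\m(N))$ is a linear combination of the $\lambda(H^j(x^t;N))$ with $j\le i$, whose coefficients depend only on $d$ and $i$.
\end{Proposition}

\begin{proof}
Let $G=\tau_{\le i}R\Gamma_\m(N)$. For $j\le i$, $H^j(x^t;N)$ is the $j$-th cohomology of $K^\bullet(x^t;R)\otimes G$. The complex $G$ has at most $i+1$ nonzero cohomology modules, all killed by $\m^a$. So each $x_l^t$ acts as zero on $G$ in the derived category. Tensoring with one Koszul factor at a time, we get
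$$
K^\bullet(x^t;R)\otimes G\cong\bigoplus_bG[-b]^{\oplus\binom db}.\qedhere
$$
\end{proof}

We will also use a standard Tauberian fact.

\begin{Remark}\label{Tauber}
Suppose that $\delta\ge1$, that $f(k)\le f(k+1)+Ck^{\delta-1}$ for $k\ge1$, and that $n^{-\delta-1}\sum_{k<n}f(k)$ converges. Then $f(k)/k^\delta$ converges. To see this, add a multiple of $k^\delta$ to make $f$ nondecreasing, and bound $f(n)$ by its averages over $[(1-\varepsilon)n,n]$ and $[n,(1+\varepsilon)n]$.
\end{Remark}

\section{Asymptotic growth on projective schemes}

Theorem \ref{Global} is the case $s=0$ of the next theorem. Frobenius estimates which are uniform in $p$ were used by Trivedi \cite{Tr} for Hilbert-Kunz multiplicities, and the discriminant argument below is that of Hochster and Huneke \cite[Section 6]{HH}.

\begin{Theorem}\label{Proj}
Suppose that $X$ is a reduced projective scheme of dimension $\le\delta$ over a field $K$ of characteristic zero, that $\cL$ is a line bundle on $X$, and that $\cK(k)$ is as in Section \ref{Prelim}. Then for every $j$ the limit
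$$
\lim_{k\to\infty}\frac{h^j(\cK(k)\otimes\cL^k)}{k^\delta}\in\RR
$$
exists.
\end{Theorem}

\begin{proof}
The case $\delta=0$ is trivial, so let $\delta\ge1$. We may assume that $K$ is algebraically closed. The map from $\cO_X$ to the sum of the structure sheaves of the $\delta$-dimensional components has kernel and cokernel of dimension $<\delta$. By Proposition \ref{Bound}, we may thus assume that $X$ is integral of dimension $\delta$. If $\sigma_l=0$, the complex is a direct sum of shifts of two complexes of the same type with fewer sections, one for $\cL$ and one for $\cL\otimes\cN_l$. So we may also assume that no $\sigma_l$ is zero.

Fix a projective embedding of $X$, and set
$$
h(k,a)=h^j(\cK(k)\otimes\cL^k(-a)),\qquad h(k)=h(k,0).
$$
Multiplication by $\sigma_l$ in degree one embeds $[\cO_X\to\cN_l^k]$ in $[\cO_X\to\cN_l^{k+1}]$, with cokernel a line bundle on a fixed divisor. Also, $\cL$ and $\cO_X(1)$ are differences of effective Cartier divisors. Hence Proposition \ref{Bound} gives
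\begin{equation}\label{Lip}
|h(k+1)-h(k)|\le Ck^{\delta-1},\qquad|h(k,a)-h(k)|\le Ck^{\delta-1}
\end{equation}
for $k\ge1$ and $0\le a\le\delta$.

We will find a constant $C$ such that for every $k\ge1$,
\begin{equation}\label{Key}
h(pk)\le p^\delta\left(h(k)+Ck^{\delta-1}\right)\quad\mbox{for all primes }p\ge p_0(k).
\end{equation}

Let $B$ be the homogeneous coordinate ring of $X$, and let $K[w_0,\ldots,w_\delta]\subset B$ be a Noether normalization by linear forms. Choose homogeneous elements $b_1,\ldots,b_n\in B$ which form a basis of the extension of quotient fields. Their discriminant $\Delta=\det({\rm Tr}(b_lb_{l'}))\in K[w]$ is a nonzero form, of degree $\gamma$ say, and $B_\Delta$ is free over $K[w]_\Delta$ on the $b_l$. Let $D\subset X$ be the divisor of $\Delta$.

Spread out all of these data, flatly, over a finitely generated $\ZZ$-subalgebra $\Lambda$ of $K$. After enlarging $\Lambda$, we may assume that the following hold over each finite residue field $\kappa$ of $\Lambda$:
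\begin{enumerate}
\item[a)] $B_\kappa$ is a domain which is a finite extension of $\kappa[w]$, and the $b_l$ are a basis of the extension of quotient fields, with discriminant $\Delta\ne0$;
\item[b)] the bound of Proposition \ref{Bound} holds for $\cO_{D_\kappa}$, with a constant independent of $\kappa$.
\end{enumerate}
Let $p$ be the characteristic of $\kappa$, and let $h_\kappa(k,a)$ be the analogue of $h(k,a)$ on $X_\kappa$.

The elements $b_l^p$ have discriminant $\Delta^p$. Since $\kappa[w]$ is normal, Cramer's rule gives
$$
\Delta^pB_\kappa\subset\sum_l\kappa[w]\,b_l^p\subset\sum_\alpha w^\alpha B_\kappa^p,
$$
where $\alpha$ runs over $\{0,\ldots,p-1\}^{\delta+1}$ and $B_\kappa^p$ is the ring of $p$-th powers. The last sum is direct, because the quotient field of $B_\kappa$ has degree $p^{\delta+1}$ over its subfield of $p$-th powers. Now keep only the degrees divisible by $p$. There are $p^\delta$ indices $\alpha$ with $p$ dividing $|\alpha|$, and for these $0\le|\alpha|/p\le\delta$. Writing ${\rm Fr}$ for the absolute Frobenius map of $X_\kappa$, we obtain a factorization of multiplication by $\Delta$,
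$$
({\rm Fr}_*\cO_{X_\kappa})(-\gamma)\longrightarrow\bigoplus_{p\,\mid\,|\alpha|}\cO_{X_\kappa}(-|\alpha|/p)\longrightarrow{\rm Fr}_*\cO_{X_\kappa}.
$$
Tensor this with $\cK(k)\otimes\cL^k$, whose pullback by ${\rm Fr}$ is $\cK(pk)\otimes\cL^{pk}$. By the projection formula, and since $\kappa$ is perfect, the map
$$
\Delta^p:H^j(\cK(pk)\otimes\cL^{pk}(-p\gamma))\longrightarrow H^j(\cK(pk)\otimes\cL^{pk})
$$
has rank at most $\sum_\alpha h_\kappa(k,|\alpha|/p)$. Its cokernel embeds in $H^j(\cK(pk)\otimes\cL^{pk}\otimes\cO_{pD_\kappa})$. The sheaf $\cO_{pD_\kappa}$ is filtered by the sheaves $\cO_{D_\kappa}(-l\gamma)$ with $0\le l<p$, so by b) the cokernel has dimension at most $pC(pk)^{\delta-1}$. Thus
\begin{equation}\label{Frob}
h_\kappa(pk,0)\le p^\delta\max_{0\le a\le\delta}h_\kappa(k,a)+Cp^\delta k^{\delta-1},
\end{equation}
with $C$ independent of $k$ and $\kappa$.

By semicontinuity, $h(pk)\le h_\kappa(pk,0)$ for every $\kappa$. For fixed $k$, we have $h_\kappa(k,a)=h(k,a)$ for $0\le a\le\delta$ at all closed points of a dense open subset of $\Spec\Lambda$. This open set contains closed points of every sufficiently large characteristic. So (\ref{Key}) follows from (\ref{Frob}) and (\ref{Lip}).

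Fix $k$. For large $n$, let $p$ be the largest prime with $pk\le n$. By the prime number theorem, $pk/n\to1$ as $n\to\infty$. By (\ref{Lip}), $h(n)\le h(pk)+C(n-pk)n^{\delta-1}$. Hence (\ref{Key}) gives
$$
\limsup_{n\to\infty}\frac{h(n)}{n^\delta}\le\frac{h(k)}{k^\delta}+\frac Ck.
$$
Taking the liminf over $k$ proves the theorem.
\end{proof}

\section{Asymptotic growth of local cohomology}\label{Local}

A complete local ring need not have a model over a finitely generated $\ZZ$-algebra. We get around this by showing that a perturbation of the equations of order $\nu$ changes the normalized lengths by $O(1/\nu)$.

\begin{Proposition}\label{Domain}
Suppose that $K$ has characteristic zero, that $T=K[[x_1,\ldots,x_d]]$, and that $B$ is a graded domain of dimension $\delta+1$ which is a quotient of $T[y]$, with $B_0=T$ and $B_1\ne0$. Set $h_B^j(k)=\lambda(H^j(x^k;B_k))$. Then $h^j_B(k)/k^\delta$ converges for every $j$.
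\end{Proposition}

\begin{proof}
For $d=0$ this is a statement about a Hilbert polynomial, so let $d\ge1$. Then $\delta\ge1$. Let $\m$ be the maximal ideal of $T$.

We first place $B$ in a family. Let $G_\bullet$ be a finite graded free resolution of $B$ over $T[y]$, with $G_0=T[y]$. By Popescu's theorem \cite[Tag 07GC]{St}, $T$ is a filtered colimit of smooth $K[x]$-algebras. So $G_\bullet$ is extended from a complex of graded free $A[y]$-modules, where $A$ is the localization of a smooth $K[x]$-algebra at the preimage of $\m$. Extend $x$ to a regular system of parameters $x,u_1,\ldots,u_n$ of $A$, and let $\tau_l\in\m$ be the image of $u_l$. With $z_l=u_l-\tau_l$, the completion of $A$ is $\cT=T[[z]]$. We thus have a complex $\cG_\bullet$ over $\cT[y]$ with $\cG_\bullet/z\cG_\bullet=G_\bullet$.

Set $\cB=H_0(\cG_\bullet)$. Nakayama's lemma, applied in each degree, shows that $\cG_\bullet$ is a resolution of $\cB$ and that $z$ is a regular sequence on $\cB$. Since $\cB/z\cB=B$ is a domain, so is $\cB$.

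Number the variables so that $y_1,\ldots,y_e$ is a transcendence basis of $B$ over $T$. The local rings of $\cT[y_1,\ldots,y_e]$ and of $\cB$ at the primes generated by $z$ both have $z$ as a regular system of parameters, and the residue field extension is finite and separable. So $\cB$ is \'etale over $\cT[y_1,\ldots,y_e]$ at $z\cB$. The non-\'etale locus is defined by a homogeneous ideal. Hence there is a form $g\in\cT[y]$, of degree $\gamma$ say, which is nonzero in $B$ and such that $\cB_g$ is \'etale over $\cT[y_1,\ldots,y_e]$. The derivations $\partial/\partial z_l$ extend uniquely to commuting $T$-linear derivations $\partial_l$ of $\cB_g$, of degree zero, which kill $y_1,\ldots,y_e$. Replacing $g$ with a power, we may assume that $g\,\partial_l\cB\subset\cB$. Then
\begin{equation}\label{Poles}
\partial^\alpha(g^{-b}\cB)\subset g^{-b-2|\alpha|}\cB\quad\mbox{for }b\ge0.
\end{equation}

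Next we construct the perturbations. Given $\nu\ge1$, choose $\eta_l\in\m^\nu$ such that $\tau_l+\eta_l$ is a polynomial, and set $B'=\cB/(z-\eta)\cB$. The ring $A'=A/(u-\tau-\eta)$ is essentially of finite type over $K$, its completion is $T$, and $B'=B''\otimes_{A'}T$ for a graded quotient $B''$ of $A'[y]$.

We use the following result from \cite[Section 3]{CdJ}; see also \cite[Tags 07VE and 07VF]{St}. Let $N_2\to N_1\to N_0$ be an exact sequence of finite $T$-modules, and let $c$ be an Artin-Rees number for both maps. Then every complex with the same terms, whose maps agree with the given ones modulo $\m^{c+1}$, is exact. Moreover, the two cokernels have the same associated graded module, as quotients of $\gr N_0$.

Apply this in each degree to $G_\bullet$ and to the mapping cone of $g$ on $G_\bullet$, which resolves $B/gB$. One number $c$ serves for all degrees, by the Artin-Rees lemma over $T[y]$. We find that for all large $\nu$, $g$ is a nonzerodivisor on $B'$, and
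\begin{equation}\label{SameGr}
\gr B'\cong\gr B,\qquad\gr(B'/gB')\cong\gr(B/gB).
\end{equation}
In particular $\dim B'=\delta+1$. Also $B'$ is reduced, since $B'_g$ is \'etale over $T[y_1,\ldots,y_e]$. So $B''$ is reduced of dimension $\delta+1$.

We now show that $h^j_{B'}(k)/k^\delta$ converges. Choose a projective $K$-variety $V$ with a rational point $o$ such that $\cO_{V,o}=A'$. Let $X$ be the closure of $\Proj B''$ in $V\times\PP^{r-1}$, and let $\cL$ be the pullback of $\cO_{\PP^{r-1}}(1)$. Then $X$ is reduced of dimension $\le\delta$. A sufficiently ample line bundle $\cN$ on $V$ has sections $\sigma_1,\ldots,\sigma_d$ which are $x_1,\ldots,x_d$ in a trivialization at $o$, and sections $\sigma_{d+1},\ldots,\sigma_s$ which generate $\m_o^d\cN$. The only common zero of the $\sigma_l$ is $o$, and at $o$ we have $\sigma_l^k\in(x_1^k,\ldots,x_d^k)$ for $l>d$. By Serre's theorem, for $k\gg0$,
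$$
h^j(X,\cK(k)\otimes\cL^k)=\lambda(H^j(\sigma^k;B''_k))=\sum_{l\le j}\binom{s-d}{j-l}h^l_{B'}(k).
$$
The convergence follows from Theorem \ref{Proj}, by induction on $j$.

It remains to prove that there is a constant $C$, independent of $\nu$, such that
\begin{equation}\label{Close}
|h^j_B(k)-h^j_{B'}(k)|\le Ck^\delta/\nu\quad\mbox{for }k\gg0.
\end{equation}
For $q\ge1$, consider the truncated Taylor series
$$
\theta_\pm=\sum_{|\alpha|<q}\frac{(\pm\eta)^\alpha}{\alpha!}\,\partial^\alpha.
$$
These operators on $\cB_g$ are $T$-linear of degree zero, and by (\ref{Poles}) they map $g^{-b}\cB$ into $g^{-b-2q}\cB$. For $f\in g^{-b}\cB$, the Leibniz rule and the identity $\exp(\xi)\exp(-\xi)=1$ give
$$
\begin{array}{rcll}
\theta_-(z_lf)&\equiv&(z_l-\eta_l)\,\theta_-(f)&\mbox{modulo }\m^{\nu q}g^{-b-2q}\cB,\\
\theta_+((z_l-\eta_l)f)&\equiv&z_l\,\theta_+(f)&\mbox{modulo }\m^{\nu q}g^{-b-2q}\cB,\\
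\theta_\pm\theta_\mp(f)&\equiv&f&\mbox{modulo }\m^{\nu q}g^{-b-4q}\cB.
\end{array}
$$
Identify $g^{-b}\cB$ with $\cB(b\gamma)$. Then $\theta_-$ and $\theta_+$ induce $T$-linear maps
$$
B_k/\m^{\nu q}B_k\longrightarrow B'_{k+2q\gamma}/\m^{\nu q}B'_{k+2q\gamma}\longrightarrow B_{k+4q\gamma}/\m^{\nu q}B_{k+4q\gamma},
$$
whose composite is multiplication by $g^{4q}$.

Let $a$ be the constant of Proposition \ref{GrBound} for $\gr B\cong\gr B'$, and take $q=\lceil(a+dk)/\nu\rceil$. Then $q\le Ck/\nu$ for $k\ge\nu$. By 1) of that proposition, if $N$ is a graded component of $B$ or $B'$, then $H^j(x^k;N)$ is computed by a complex which depends functorially on $N/\m^{\nu q}N$. Therefore
$$
g^{4q}:H^j(x^k;B_k)\to H^j(x^k;B_{k+4q\gamma})\quad\mbox{factors through}\quad H^j(x^k;B'_{k+2q\gamma}).
$$
Apply 2) of the same proposition to $B/gB$ and $B'/gB'$, which have dimension $\le\delta$. For $k\gg0$ and $k\le k'\le k+4q\gamma$, multiplication by $g$ on $H^j(x^k;B_{k'})$ and on $H^j(x^k;B'_{k'})$ has kernel and cokernel of length at most $Ck^{\delta-1}$. By (\ref{SameGr}), this constant does not depend on $\nu$. Hence
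$$
h^j_B(k)\le\lambda(H^j(x^k;B'_{k+2q\gamma}))+4qCk^{\delta-1}\le h^j_{B'}(k)+6qCk^{\delta-1}.
$$
Applying $\theta_+$ before $\theta_-$ gives the same inequality with $B$ and $B'$ exchanged. This proves (\ref{Close}).

The limsup and the liminf of $h^j_B(k)/k^\delta$ thus differ by at most $2C/\nu$ for every large $\nu$, so they are equal.
\end{proof}

To pass to modules, we split the nilpotent structure after a finite modification. Li \cite[Section 3]{Li} uses this device for proper schemes over a field.

\begin{Proposition}\label{Koszul}
Suppose that $R$ is a complete local ring containing $\QQ$, and that $M$ is a graded $R[y]$-module with $\dim M\le\delta+1$, where $\delta\ge1$. Then $R$ has a system of parameters $x$ such that $\lambda(H^j(x^{ck};M_k))/k^\delta$ converges for all $j$ and all $c\ge1$.
\end{Proposition}

\begin{proof}
Discarding components of low degree, we may assume that no associated prime of $M$ contains all of the $y_l$. Consider the finitely many primes $\p$ of $R$ which are contractions of primes of dimension $\delta+1$ in the support of $M$. By prime avoidance, we can choose a system of parameters $x_d,x_{d-1},\ldots,x_1$, in this order, so that $x_l$ lies in every such $\p$ with $\dim R/\p<l$.

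Replace $x$ with $x^c$. Let $K$ be a coefficient field of $R$, let $T=K[[x]]$, and regard $M$ as a $T[y]$-module. If $\dim R/\p=d'$, then $x_1,\ldots,x_{d'}$ is a system of parameters of $R/\p$, so $\p\cap T=(x_{d'+1},\ldots,x_d)$. By Proposition \ref{GrBound}, a homomorphism whose kernel and cokernel have dimension $\le\delta$ changes the lengths in question by $O(k^{\delta-1})$. We use this repeatedly.

Map $M$ to the direct sum of its images in the $M_P$, where $P$ runs over the primes of dimension $\delta+1$ in its support. This reduces us to the case that $M$ has a single associated prime $P$, with $P\cap T=(x_{d'+1},\ldots,x_d)$. Set
$$
S=T[y]/{\rm Ann}(M),\qquad B=S/P,\qquad T'=K[[x_1,\ldots,x_{d'}]]\subset B.
$$
The $x_l$ with $l>d'$ are nilpotent in $S$. So for $k\gg0$, $K^\bullet(x^k;M_k)$ is a direct sum of shifts of the Koszul complex on $x_1^k,\ldots,x_{d'}^k$, and it suffices to consider the latter.

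Let $y_1,\ldots,y_e$ be a transcendence basis of $B$ over $T'$. Let $S^*\supset S$ and $M^*\supset M$ be obtained by inverting the homogeneous elements outside $P$. Then $S^*=S_0^*[y_1,y_1^{-1}]$, where $S_0^*$ is an Artin local ring. This ring contains the quotient field of $T'[y_2/y_1,\ldots,y_e/y_1]$, and its residue field is finite and separable over that field. By Hensel's lemma, the inclusion $B\subset S^*/PS^*$ lifts to a graded $T'$-algebra homomorphism $\rho:B\to S^*$.

Let $S'\subset S^*$ be generated over $S$ by the nilpotent elements $\rho(y_l)-y_l$. It is finite over $S$. It is also finite over $\rho(B)$, over which it is generated by these elements and by $x_{d'+1},\ldots,x_d$. So $M'=S'M\subset M^*$ is finitely generated both over $S$ and over $B$, and $\dim M'/M\le\delta$. The two module structures agree on $T'$, so they give the same Koszul complexes on $x_1^k,\ldots,x_{d'}^k$.

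As a $B$-module, $M'$ contains a submodule $\bigoplus B(-a_l)$, with all $a_l\ge0$, such that the quotient has dimension $\le\delta$. Each $B(-a_l)$ embeds in $B$ through $y_1^{a_l}$, again with cokernel of dimension $\le\delta$. The result now follows from Proposition \ref{Domain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $R$ is complete. Let $N_k$ be $M_k$ or $R/I^k$. By Propositions \ref{Linear} and \ref{Split}, there is a $c$ such that for any system of parameters $x$ and all $k\gg0$, $\lambda(H^i_\m(N_k))$ is a fixed linear combination of the $\lambda(H^j(x^{ck};N_k))$ with $j\le i$. Together with Proposition \ref{Koszul}, this proves 1).

We now prove 2). First suppose that $i\le d-2$. Choose $x$ by applying Proposition \ref{Koszul} to $\bigoplus I^k$, which has dimension $\le d+1$. The ring $R$ contains a free $K[[x]]$-module with quotient $N$ of dimension $<d$. Applying Proposition \ref{GrBound} to $N[y_1]$, we get $\lambda(H^j(x^{ck};R))=O(k^{d-1})$ for $j<d$. Hence for $j\le i$,
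$$
\lambda(H^j(x^{ck};R/I^k))=\lambda(H^{j+1}(x^{ck};I^k))+O(k^{d-1}),
$$
and the limit exists.

Now suppose that $i\ge d-1$. We use the notation of the proof of Proposition \ref{Linear}. If $\p\ne\n$ and $I_\p\ne R_\p$, then (\ref{pds}) gives $\pd I^k_\p<s-d$ for $k\gg0$. A nonzero finite $R_\p$-module has projective dimension at least $s-d$ over $Q_\p$, so $I^k_\p=0$ for $k\gg0$. The supports of the modules $I^k/I^{k+1}$ form a descending chain, so these modules have finite length for $k\ge k_0$, say. Taking $k_0$ large, we find that $H^i_\m(R/I^k)$ is independent of $k\ge k_0$ if $i>0$, while
$$
\lambda(H^0_\m(R/I^k))=\lambda(H^0_\m(R/I^{k_0}))+\lambda(I^{k_0}/I^k)
$$
is eventually a polynomial of degree $\le d$. The limit exists in both cases.
\end{proof}

\section{Epsilon multiplicity in arbitrary characteristic}\label{Eps}

This section rests on two known results. The first is \cite[Theorem 1.1]{C4}: if $J$ is an ideal in a Noetherian local ring $(A,\mathfrak M)$, then $\lambda(H^0_{\mathfrak M}(A/J^n))/n^{\dim A}$ converges. It is used nowhere else in this paper. The second is Swanson's theorem \cite{Sw} on the linear growth of primary decompositions. Applied as in \cite{C1} to the ideal of $\Sym(F)$ generated by $E$, it gives a positive integer $\tau$ such that $\m^{\tau k}H^0_\m(F^k/E^k)=0$ for all $k$.

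\begin{proof}[Proof of Theorem \ref{EpsThm}]
We may assume that $R$ is complete. If $e=0$ then $E=0$ and the lengths vanish, so let $e\ge1$. Set $A=R[E]$, $\delta=d+e-1$ and $f(k)=\lambda(H^0_\m(F^k/E^k))$. Choose a nonzerodivisor $x\in\m$.

Let $N$ be a finitely generated graded $A$-module of dimension $\le a+1$, with $a\ge0$. Then $H^0_\m(N)$ is finitely generated and is killed by a power of $\m$, so
\begin{equation}\label{H0}
\lambda(H^0_\m(N_k))\le C(k+1)^a.
\end{equation}
If $x$ is a nonzerodivisor on $N$ and $a\ge1$, we apply this to $N/xN$ and get
\begin{equation}\label{H1}
\lambda(0:_{H^1_\m(N_k)}x^t)=\lambda(H^0_\m(N_k/x^tN_k))\le Ct(k+1)^{a-1}.
\end{equation}

First suppose that $d\ge2$, so that $\delta\ge2$. Let $U=(0:_{H^1_\m(E^k)}x^t)$ and $u(k,t)=\lambda(U)$. We claim that
\begin{equation}\label{uf}
0\le u(k,t)-f(k)\le C(t+k+1)(k+1)^{\delta-2}\quad\mbox{for }t\ge\tau k.
\end{equation}
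The module $H^0_\m(F^k/E^k)$ is the kernel of $H^1_\m(E^k)\to H^1_\m(F^k)$, and it lies in $U$. By local duality, the annihilator of $H^1_\m(R)$ has dimension $\le1$, so it contains an element $g$ which lies in no prime of dimension $d$. Then
$$
0\le u(k,t)-f(k)\le\lambda(U/gU)=\lambda(0:_Ug).
$$
The modules $N=(0:_Ag)$ and $A/gA$ have dimension $\le\delta$. Factoring multiplication by $g$ through $gE^k$, we get a map from $(0:_Ug)$ to $H^0_\m(E^k/gE^k)$, whose kernel lies in $(0:_{H^1_\m(N_k)}x^t)$. So (\ref{uf}) follows from (\ref{H0}) and (\ref{H1}).

For an integer $c>\tau$, let $J=x^cA+A_+$ and $\mathfrak M=\m+A_+$. Then
$$
A/J^n=\bigoplus_{k<n}E^k/x^{c(n-k)}E^k,\qquad\lambda(H^0_{\mathfrak M}(A/J^n))=\sum_{k<n}u(k,c(n-k)).
$$
By \cite{C4}, applied to $A_{\mathfrak M}$, the last sum divided by $n^{\delta+1}$ converges. We compare it with $\sum_{k<n}f(k)$. By (\ref{uf}), the indices with $c(n-k)\ge\tau n$ contribute $O(n^\delta)$ to the difference, for fixed $c$. There are at most $\tau n/c$ other indices. For each of these, both $u(k,c(n-k))$ and $f(k)\le u(k,\tau k)$ are at most $Cn^\delta$ by (\ref{H1}), with $C$ independent of $c$. Letting $c\to\infty$, we conclude that $n^{-\delta-1}\sum_{k<n}f(k)$ converges.

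Choose $v\in E$ which is part of a basis of $E$ over the total ring of fractions. It is a nonzerodivisor on $\Sym(F)$, so the kernel of
$$
v:H^0_\m(F^k/E^k)\to H^0_\m(F^{k+1}/E^{k+1})
$$
embeds in $H^0_\m(E^{k+1}/vE^k)$. By (\ref{H0}), $f(k)\le f(k+1)+Ck^{\delta-1}$, and Remark \ref{Tauber} finishes this case.

Now suppose that $d=1$, so that $\delta=e$. The total ring of fractions $R_x$ is a product of Artin local rings. The normalization of $R_{\rm red}$ gives a discrete valuation on each of their residue fields. In each factor, choose a basis of $E_x$ in whose coordinate matrix a maximal square submatrix with determinant of least value is the identity. The coordinates of this basis are then integral over $R$. Together with the idempotents of $R_x$, they generate a finite $R$-algebra $R'\subset R_x$, and $E'=E_x\cap(F\otimes R')$ is a free direct summand of $F\otimes R'$ of rank $e$.

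Choose $a$ with $x^aR'\subset R$. Then
$$
x^aE'^k\subset E^k:_{F^k}\m^\infty\subset E'^k\quad\mbox{and}\quad x^a(R'E)^k\subset E^k\subset(R'E)^k.
$$
Hence $f(k)=\lambda(E'^k/(R'E)^k)+O(k^{e-1})$. By the theorem of Buchsbaum and Rim \cite{BR}, the first term is eventually a polynomial of degree $\le e$.
\end{proof}

\section{Examples}\label{Examples}

The first example comes from the flag variety of ${\rm SL}_3$, on which line bundles have extra cohomology in positive characteristic \cite{Gr}. The link with monomial complete intersections is developed in \cite{KMRR}, and the Frobenius syzygy which we use is familiar from the study of their Lefschetz properties \cite{BK}. We give the short computation that we need.

\begin{proof}[Proof of 1) of Theorem \ref{Counter}]
Let $K$ have characteristic $p>0$, and let $R$ be the localization of $K[x_1,x_2,x_3]$ at the origin. Let $E=R^3/R(x_1,x_2,x_3)$, embedded in $F=\bigwedge^2R^3$ by the exterior product with $(x_1,x_2,x_3)$. It has rank $2$, and is free on the punctured spectrum. Put $\phi=x_1y_1+x_2y_2+x_3y_3$. As $\Sym(E)=R[y]/(\phi)$ is a domain, it equals $R[E]$. Thus $E^k$ has depth $\ge2$, and $H^1_\m(F^k/E^k)\cong H^2_\m(E^k)$ is dual to the module of finite length
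$$
N_k=\Ext^1_R(E^k,R)={\rm coker}(\phi:K[x]\otimes D_k\to K[x]\otimes D_{k-1}).
$$
Here $D_k$ has the basis $y^{-\beta}$ with $\beta\in\NN^3$ and $|\beta|=k$, and the $y_l$ act by contraction. We grade $N_k$ by the degree in $x$, and set $\ell(k)=\lambda(N_k)$.

Let $a=(a_1,a_2,a_3)$ have positive entries. The span of the monomials $x^\alpha y^{-\beta}$ with $\alpha_l+\beta_l=a_l-1$ is isomorphic to $K[w]/(w_1^{a_1},w_2^{a_2},w_3^{a_3})$, with $x_ly_l$ acting as $w_l$. Therefore
\begin{equation}\label{Weights}
(N_k)_b=\bigoplus_{|a|=b+k+2}(A_a)_b,\qquad A_a=K[w]/(w_1+w_2+w_3,w_1^{a_1},w_2^{a_2},w_3^{a_3}).
\end{equation}
We regard $A_a$ as a quotient of the polynomial ring $K[w_1,w_2]$. In degree $b$, the dimension of the target of $\phi$ exceeds that of its source by $(b+1)(k+1)(k-b)/2$. So
\begin{equation}\label{Low}
\sum_{b<k}\dim(N_k)_b\ge\frac{k+1}2\binom{k+2}3\sim\frac{k^4}{12},
\end{equation}
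with equality if $\phi$ is injective in these degrees.

Let $q$ be a power of $p$, and first take $k=q-1$. We claim that $(N_k)_k=0$, that is, that $(A_a)_{q-1}=0$ when $|a|=2q$. If some $a_l\ge q$, the other two powers already generate all forms of degree $q-1$. Otherwise, since $\sum(q-a_l)=q$, it suffices to show that a relation $\sum c_lw_l^{a_l}=0$ of degree $q-1$ is trivial. Multiplying it by $\prod w_l^{q-a_l}$ gives $\sum c'_lw_l^q=0$, where $c'_l=c_l\prod_{l'\ne l}w_{l'}^{q-a_{l'}}$ has degree $q-1$. Since $w_1^q+w_2^q+w_3^q=0$, we get $c_1'=c_2'=c_3'$. This common value is divisible by $\prod w_l^{q-a_l}$, which has degree $q$, so it is zero. The claim follows.

Thus $\phi$ is bijective in degree $k$. It is therefore surjective in higher degrees and injective in lower degrees, and $\ell(k)/k^4\to1/12$ along $k=q-1$.

Next take $k=\lfloor5q/4\rfloor-1$, with $q$ large. Suppose that all $a_l\le q$ and that $|a|\ge2k+2$, and put $b=|a|-k-2\ge k$. The relation $\sum w_l^{q-a_l}w_l^{a_l}=0$ gives $b+1-q$ independent relations in degree $b$. Hence
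\begin{equation}\label{Extra}
\dim(A_a)_b\ge(b+1)-\sum_l(b+1-a_l)+(b+1-q)=k+1-q.
\end{equation}
The number of such $a$ is asymptotic to $q^3/48$. With (\ref{Weights}) and (\ref{Low}), this gives
$$
\limsup_{k\to\infty}\frac{\ell(k)}{k^4}\ge\frac1{12}+\frac1{192}\left(\frac45\right)^4.
$$
So $\lambda(H^1_\m(F^k/E^k))/k^4$ has no limit.

Now let $(R',\m')$ be the local ring of $K[x,y]/(\phi)$ at the origin, which has dimension $5$, and let $I=(y_1,y_2,y_3)$. Then $R'/I^n=\bigoplus_{k<n}E^k$ has depth $\ge2$, and $\lambda(H^2_{\m'}(R'/I^n))=\sum_{k<n}\ell(k)$. In the sum $\ell(k)=\sum_a\dim(A_a)_{|a|-k-2}$, a term can be nonzero only if all $a_l\le k$. Also $\dim(A_a)_b\le\dim(A_a)_{b-1}+1$. Thus $\ell(k)\le\ell(k+1)+k^3$. By Remark \ref{Tauber}, $\lambda(H^2_{\m'}(R'/I^n))/n^5$ has no limit.

Finally, let $X\subset\PP^2\times\PP^2$ be the smooth threefold defined by $\phi$. Then
$$
H^2(X,\cO_X(k,-k-2))=(N_k)_k.
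$$
This vanishes for $k=q-1$. By (\ref{Extra}), it has dimension at least $(1+o(1))q^3/32$ for $k=\lfloor5q/4\rfloor-1$. Twisting by $\cO_X(0,2)$ changes the dimension by $O(k^2)$. So $h^2(X,\cL^k)/k^3$ has no limit for $\cL=\cO_X(1,-1)$.
\end{proof}

The second example uses the square of an elliptic curve, as do the examples of \cite{CHST} and \cite{CH}.

\begin{proof}[Proof of 2) of Theorem \ref{Counter}]
Let $A$ be the square of a complex elliptic curve, with fibers $F_1,F_2$ and diagonal $\Delta$. These three curves have self-intersection $0$, and any two of them have intersection number $1$. On $Z=A\times\PP^2\times\PP^3$, consider the globally generated classes
$$
L=(3\Delta,1,0),\qquad H=(3F_1+3F_2,1,0),\qquad H'=(3F_2,0,1).
$$
We have $nL+tH+sH'=(D,n+t,s)$, where $D=3(n\Delta+tF_1+(t+s)F_2)$. For $n\ge0$, set
$$
G^q_n=\bigoplus_{t,s\ge0}H^q(Z,nL+tH+sH'),\qquad S_n=G_n^0.
$$
Since $L+H+H'$ is ample, $\bigoplus S_n$ is a finitely generated normal domain of dimension $10$. Choose $c$ such that $\bigoplus S_{cn}$ is generated by $S_c$ over $S_0$. Let $R$ be the localization of this subring at its irrelevant maximal ideal, and let $I=S_cR$. If $\n$ is the irrelevant maximal ideal of $S_0$, then
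$$
H^8_\m(R/I^k)=\bigoplus_{n<k}H^8_\n(S_{cn}).
$$

Let $Y=\Spec_Z\bigoplus_{t,s\ge0}\cO_Z(tH+sH')$. The map $Y\to\Spec S_0$ is proper, and the preimage of $\n$ is the zero section $Z$. So there is a spectral sequence
$$
H^a_\n(G^q_n)\Longrightarrow H^{a+q}_Z(Y,nL)=\bigoplus_{t,s<0}H^{a+q-2}(Z,nL+tH+sH').
$$
For $n,t,s\ge0$, the divisor $D$ is ample unless $t=ns=0$. By the K\"unneth formula, $G^q_n=0$ for $q>2$, the module $G^2_n$ has finite length, and $G^1_n$ has Krull dimension $\le5$. So the terms with $q>0$ vanish in total degrees $7$ and $8$. Applying the K\"unneth formula again,
$$
H^8_\n(S_n)=\bigoplus_{t,s<0}H^1(A,D)\otimes H^2(\PP^2,\cO(n+t))\otimes H^3(\PP^3,\cO(s)).
$$
Put $a=-n-t$ and $b=-s$. Only terms with $a\ge3$ and $b\ge4$ occur, and
$$
\chi(A,D)=D^2/2=9(a(a+b)-n^2),\qquad D\cdot F_2=-3a<0.
$$
If $a(a+b)>n^2$, then $-D$ is ample and $H^1(A,D)=0$. Hence $H^8_\n(S_n)$ has finite length. On the other hand, $h^1(A,D)\ge-\chi(A,D)$, so the terms with $a=3$ give
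$$
\lambda(H^8_\n(S_n))\ge\sum_{4\le b<n^2/3-3}9(n^2-9-3b)\binom{b-1}3.
$$
The right side is asymptotic to a positive multiple of $n^{10}$. Thus $\lambda(H^8_\m(R/I^k))$ is at least a positive multiple of $k^{11}$ for large $k$.
\end{proof}

\end{document}
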